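\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title[Boutroux ansatz in arbitrary rank]{Boutroux ansatz for isomonodromy deformations of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Boutroux ansatz for the Jimbo--Miwa--Ueno equations with an irregular singular point. The result holds in any rank, for every solution, and locally uniformly in the direction of approach to infinity. The solution is asymptotically isospectral, and its spectral curve tends to a curve satisfying the Boutroux equations. We characterise this curve by the monodromy data, obtain the phase relations when it is irreducible, and find the growth of the $\tau$-function and the limit distribution of poles. We also show that the Boutroux equations have at most one nondegenerate solution. No Stokes graph is used.

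\medskip\noindent
2020 \textit{Mathematics Subject Classification.} 34M56, 34M55, 34M60, 14H70.

\noindent
\textit{Key words and phrases.} Isomonodromy deformation; Boutroux equations; spectral curve; WKB analysis; harmonic filtration; $\tau$-function.
\end{abstract}
\maketitle

\section{Introduction}\label{sc1}

Boutroux \cite{Bo} discovered that near infinity Painlev\'e transcendents resemble elliptic functions, whose modulus depends on the direction and is fixed by two real conditions on periods. This ansatz has since been established one equation at a time \cite{JK}, \cite{Ki}, \cite{FIKN}. For the degenerate third Painlev\'e equation
\begin{equation}\label{1.1}
y''=\frac{(y')^2}{y}-\frac{y'}{x}-2y^2+\frac{3a}{x}+\frac1y
\end{equation}
it is due to Shimomura \cite{Sh}, who treats generic monodromy data and directions $\arg x\notin(\pi/3)\mathbb{Z}$.

These equations describe isomonodromy deformations of systems
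\begin{equation}\label{1.2}
\frac{d\Psi}{d\lambda}=tA(\lambda)\Psi,
\end{equation}
where $A$ is a rational $n\times n$ matrix, $n=2$, and $t$ is large. For any $n$ and any number of poles the deformation equations were found by Jimbo, Miwa and Ueno \cite{JMU}. It has long been expected that their solutions degenerate, as $t\to\infty$, into algebro-geometric solutions on a curve satisfying the Boutroux equations. The autonomous limit goes back to Garnier \cite{Ga}. The formal theory is developed in \cite{Mo}, \cite{Ta}, \cite{Kr2}, and a monodromy approach for generic data in \cite{Ka}. Solutions of the Boutroux equations themselves are studied in \cite{Be}, \cite{EO}.

The usual proofs start from a solution of the Boutroux equations, draw its Stokes graph, and solve the inverse monodromy problem. Special directions and special data need separate treatment. For $n\ge3$ there is a further obstacle: Stokes curves cross and generate new ones \cite{BNR}, \cite{GMN}.

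We prove the ansatz for all $n$, all solutions and all directions by arguing in the opposite order. We start from an arbitrary solution and show that it has limits. In any such limit the growth rates of the solutions of \eqref{1.2} define a filtration depending on $\lambda$. The maximum principle shows that the weights of this filtration form a single-valued harmonic function on the spectral curve, which gives the Boutroux equations. A second use of the maximum principle shows that the curve is determined by the monodromy data.

Several ideas are borrowed. WKB limits were interpreted as harmonic maps to buildings by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, and our uniqueness proof is an elementary form of the convexity argument for such maps \cite{GS}. The link between exact Lagrangian surfaces, filtrations and Stokes data appears in \cite{STWZ}. Proposition \ref{semistable} adapts Langton's method \cite{La}, and Lemma \ref{nonvanish} is a multicomponent analogue of a result of Segal and Wilson \cite{SW}.

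Section \ref{sc2} states the results, and Section \ref{sc3} collects local WKB facts. Section \ref{sc4} proves an a priori estimate, from which compactness is derived in Section \ref{sc5}. The filtrations are studied in Section \ref{sc6}. The asymptotic theorems are proved in Section \ref{sc7}, and the uniqueness theorem for the Boutroux equations in Section \ref{sc8}.

Our notation is as follows.

(1) $f\ll g$ means $f=O(g)$. Outside \eqref{1.1} and Example \ref{ex1}, a prime on a function denotes $d/d\lambda$.

(2) For a coefficient matrix $A$, $\|A\|$ is the largest modulus of a coefficient in the partial fraction expansions of its entries.

\section{Main results}\label{sc2}

\subsection{Monodromy data}
We adopt the setting of \cite{JMU}. The form $A\,d\lambda$ has poles of order at most $r_\nu+1$ at distinct points $a_1,\dots,a_m$, $a_\infty=\infty$, and $r_\infty\ge1$. Put $z_\nu=(\lambda-a_\nu)^{-1}$, $z_\infty=\lambda$. At $a_\nu$, system \eqref{1.2} has a formal solution
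\[
\hat\Phi_\nu e^{T_\nu},\qquad T_\nu=tQ_\nu(z_\nu)+\Theta_\nu\log z_\nu .
\]
Here $\hat\Phi_\nu$ is an invertible power series in $1/z_\nu$, $\hat\Phi_\infty(\infty)=I$, and $\Theta_\nu$ is diagonal. If $r_\nu\ge1$, then $Q_\nu=\diag(q_{\nu i})$ is a polynomial of degree $r_\nu$ without constant term, whose leading coefficient has distinct entries $\kappa_{\nu i}$. If $r_\nu=0$, then $Q_\nu=0$, the entries of $\Theta_\nu$ are distinct modulo $\mathbb{Z}$, and the formal solution converges to a solution $\Psi_\nu$.

Let $r_\nu\ge1$. Call $\theta\in\RR$ \emph{regular} if $e^{i\theta}(\kappa_{\nu i}-\kappa_{\nu j})\notin\RR$ for all $i\ne j$, and \emph{singular} otherwise. For regular $\theta$ there is a unique solution $\Psi_{\nu\theta}\sim\hat\Phi_\nu e^{T_\nu}$ in $|r_\nu\arg z_\nu-\theta|\le\pi/2$. When $\theta$ crosses a singular value, this solution is multiplied on the right by a Stokes matrix $S$. The $(i,j)$ entry of $S-I$ vanishes unless $e^{i\theta}(\kappa_{\nu i}-\kappa_{\nu j})<0$.

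Let $\Psi$ be one of the $\Psi_{\infty\theta}$, and write $\Psi_{\nu\theta}=\Psi C_{\nu\theta}$, $\Psi_\nu=\Psi C_\nu$. These matrices $C$ and the monodromy matrices of $\Psi$ are the \emph{monodromy data}.

The times $s=(a_\nu,Q_\nu)_\nu$ fill a domain in some $\CC^d$. Let $\mathcal S$ be its universal covering, and put $t\cdot s=(a_\nu,tQ_\nu)_\nu$ for $t>0$. A \emph{solution} of the deformation equations is a family of systems with constant $\Theta_\nu$ and constant monodromy data. Its coefficient matrix is meromorphic on $\mathcal S$, and the polar set $\mathcal P$ is the zero set of a holomorphic function $\tau$ (\cite{Mi}, \cite{Pa}). We write the coefficient matrix at the time $t\cdot s$ as $tA(t,s)$, so that $s$ plays the role of the direction.

Introduce fast variables $\sigma=(\alpha_\nu,P_\nu)_\nu\in\CC^d$, where $P_\nu=\diag(p_{\nu i})$ and $\alpha_\infty=0$. For $A=A(t,s+\sigma/t)$ the equations of \cite{JMU} read
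\begin{align}
dA&=[\Omega,A]+t^{-1}\Omega', &
\Omega&=\sum_\nu\Bigl[\sum_i\Pi_{\nu i}\,dp_{\nu i}-A\,d\alpha_\nu\Bigr]_\nu,\label{2.1}\\
d\log\tau&=t\eta, &
\eta&=\sum_\nu\Res_{a_\nu}\Bigl(\tfrac12\tr A^2\,d\alpha_\nu-\sum_i\mu_{\nu i}\,dp_{\nu i}\Bigr)d\lambda.\label{2.2}
\end{align}
Here $\mu_{\nu i}$ and $\Pi_{\nu i}$ are the eigenvalues and spectral projectors of $A$ near an irregular pole, and $[\;]_\nu$ is the principal part (the polynomial part if $\nu=\infty$). Freezing $s$ and dropping $t^{-1}\Omega'$ gives the autonomous isospectral system
\begin{equation}\label{2.3}
dB=[\Omega(B),B].
\end{equation}
It is a linear flow on the Jacobian of the spectral curve, and on a smooth curve it is solved by theta-functions \cite{Kr1}.

\subsection{Spectral curves and Boutroux equations}
Let $\Sigma(A)$ be the curve $\det(\mu-A(\lambda))=0$. Distances between such curves are measured by the coefficients of $\prod_{\nu\le m}(\lambda-a_\nu)^{n(r_\nu+1)}\det(\mu-A)$.

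A \emph{spectral curve for $s$} is a curve $\Sigma=\Sigma(B)$, with poles as above, such that $\mu_{\nu i}d\lambda-dq_{\nu i}$ is holomorphic at each irregular pole and $B$ has a nilpotent residue at each Fuchsian pole. Let $\mathcal E$ be the finite set consisting of the poles and the points where $B$ has a multiple eigenvalue. Let $\Sigma^\circ$ be the part of $\Sigma$ over $\mathbb{P}^1\setminus\mathcal E$. The \emph{Boutroux equations} are
\begin{equation}\label{2.4}
\re\oint_\gamma\mu\,d\lambda=0\qquad\text{for every closed path $\gamma$ in $\Sigma^\circ$.}
\end{equation}
We call $\Sigma$ \emph{nondegenerate} if it is irreducible, smooth away from the poles, and smooth over each Fuchsian pole in the coordinates $\lambda$, $(\lambda-a_\nu)\mu$.

\subsection{Harmonic filtrations}\label{ssc2.3}
A \emph{semi-filtration} of an $n$-dimensional space $V$ is a function $u:V\to\RR\cup\{-\infty\}$ with
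\[
u(0)=-\infty,\quad u(cv)=u(v)\ \ (c\neq0),\quad u(v_1+v_2)\le\max\{u(v_1),u(v_2)\}.
\]
It takes at most $n$ finite values, and is a \emph{filtration} if it is finite on $V\setminus\{0\}$. A basis $(v_j)$ is \emph{adapted} to a filtration $u$ if $u(\sum c_jv_j)=\max_{c_j\ne0}u(v_j)$. The numbers $u(v_j)$ are then the \emph{weights} of $u$, and their sum is $\deg u$. We use two standard facts. Any two filtrations have a common adapted basis. Every basis satisfies $\sum u(v_j)\ge\deg u$, with equality exactly when it is adapted.

The monodromy matrices define a local system $V$, whose sections $v$ label the vector solutions $\Psi v$. Let $\Sigma$ be a spectral curve for $s$, with local sheets $\mu_1,\dots,\mu_n$. A \emph{harmonic filtration over $\Sigma$} is a family of filtrations $u_\lambda$ of $V_\lambda$, $\lambda\notin\mathcal E$, with the following properties.

(H1) Near each point there are real functions $w_i$ with $dw_i=\re(\mu_i\,d\lambda)$ and constant semi-filtrations $\ell_i$ such that $u_\lambda=\max_i(w_i(\lambda)+\ell_i)$, and the weights of $u_\lambda$ are $w_1(\lambda),\dots,w_n(\lambda)$.

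(H2) If $\theta$ is regular, $|r_\nu\arg z_\nu-\theta|\le\pi/4$ and $|z_\nu|$ is large, then the columns of $C_{\nu\theta}$ form an adapted basis, and the $i$-th column has the weight belonging to the sheet $\mu_{\nu i}$.

No difference $w_i-w_j$ with $i\ne j$ is constant, so the weights determine the functions $w_i$. These therefore patch to a single-valued function $w$ on $\Sigma^\circ$ with $dw=\re(\mu\,d\lambda)$. Hence \emph{a curve carrying a harmonic filtration satisfies \eqref{2.4}}.

A closed path $\gamma$ in $\Sigma^\circ$ now gives a number $\chi_\gamma$. Cut $\gamma$ into short arcs at points $p_0,\dots,p_N=p_0$ over which the weights are distinct, moving $\gamma$ slightly if necessary. On the arc from $p_{j-1}$ to $p_j$ take a section $v_j$ of $V$ with $u(v_j)=w$ at both ends. Scale these sections so that $u(v_j-v_{j+1})<w$ at $p_j$. Then $\chi_\gamma$ is defined by $u(v_N-\chi_\gamma v_1)<w$ at $p_0$.

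\subsection{Main theorems}
For a compact set $K\subset\mathcal S$ and $\delta>0$, define the cheese-like domain
\[
\mathcal C(K,\delta)=\{(t,s)\mid s\in K,\ \ t\cdot(s+\sigma/t)\notin\mathcal P\ \text{ for }|\sigma|<\delta\},
\]
where $t$ is understood to be large. In Theorems \ref{thm1}--\ref{thm4}, $A$ is an arbitrary solution.

\begin{thm}\label{thm1}
There is a continuous family $\Sigma_s$, $s\in\mathcal S$, of spectral curves satisfying the Boutroux equations, with the following properties.

$(1)$ At each point of $\mathcal C(K,\delta)$ there is a diagonal matrix $D$ with $\|DAD^{-1}\|\ll1$ and $\log\|D^{\pm1}\|\ll t$. Moreover $\Sigma(A(t,s))\to\Sigma_s$ uniformly as $t\to\infty$ in $\mathcal C(K,\delta)$.

$(2)$ Let $t_k\to\infty$ and $s_k\to s_0$. After passing to a subsequence, there are diagonal matrices $D_k$ and a proper analytic subset $Z\subset\CC^d$ such that
\begin{equation}\label{2.5}
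D_kA(t_k,s_k+\sigma/t_k)D_k^{-1}\to B(\sigma)
\end{equation}
locally uniformly in $\CC^d\setminus Z$. Here $B$ is a meromorphic solution of \eqref{2.3} with spectral curve $\Sigma_{s_0}$.
\end{thm}

By (2), if $\delta$ is small and $t$ is large, the holes of the cheese take up an arbitrarily small part of each ball $|\sigma|\le1$.

\begin{thm}\label{thm2}
The curve $\Sigma_s$ is the unique spectral curve for $s$ over which the monodromy data admit a harmonic filtration. If $\Sigma_s$ is irreducible, this filtration is unique up to an additive constant.
\end{thm}

\begin{thm}\label{thm3}
Suppose that $\Sigma_{s_0}$ is irreducible, and let $\gamma$ be a closed path in $\Sigma_{s_0}^\circ$. Then $\chi_\gamma$ is well defined and belongs to the field generated by the entries of the monodromy data. For $(t,s)\in\mathcal C(K,\delta)$ with $s$ near $s_0$,
\begin{equation}\label{2.6}
\exp\oint_\gamma(t\mu-l\,r')\,d\lambda=\chi_\gamma\bigl(1+O(t^{-1})\bigr).
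\end{equation}
Here $\gamma$ is transported to $\Sigma(A(t,s))$, and $l$, $r$ are left and right eigenvectors of $A(t,s)$ for $\mu$, single-valued on $\gamma$, with $lr=1$.
\end{thm}

Formula \eqref{2.6} is the general form of the relations \cite[Proposition 6.1]{Sh}, from which the phase shift is obtained there.

\begin{thm}\label{thm4}
Define, by residues on $\Sigma_s$,
\[
F(s)=-\tfrac12\re\sum_{\nu,i}\Res_{a_\nu}q_{\nu i}\,\mu_{\nu i}\,d\lambda .
\]
Then $t^{-2}\log|\tau(t\cdot s)|\to F(s)$ uniformly in $\mathcal C(K,\delta)$, and in $L^1_{\mathrm{loc}}(\mathcal S)$. Consequently $t^{-2}$ times the divisor of $s\mapsto\tau(t\cdot s)$ tends to $(i/\pi)\partial\bar\partial F$ as a current.
\end{thm}

Fix $s$. Call a solution \emph{general} if the entries of its monodromy data satisfy only those polynomial relations over $\mathbb{Q}$ that hold for all solutions. This excludes a countable union of proper analytic sets of initial values (Section \ref{sc8}).

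\begin{thm}\label{thm5}
All general solutions have the same curve $\Sigma_s=\Sigma_s^{\mathrm{gen}}$. Every nondegenerate spectral curve for $s$ satisfying \eqref{2.4} equals $\Sigma_s^{\mathrm{gen}}$, so there is at most one such curve. For any solution with nondegenerate $\Sigma_s$, we have $|\Sigma(A(t,s))-\Sigma_s|\ll t^{-1}$ in $\mathcal C(\{s\},\delta)$.
\end{thm}

\begin{rem}
We obtain no rate of convergence to degenerate curves, and we do not decide whether $\Sigma_s^{\mathrm{gen}}$ is nondegenerate for almost all $s$. Nor do we write out the theta-function formulas that result from \eqref{2.6}.
\end{rem}

\subsection{Examples}
\begin{exa}\label{ex1}
Up to diagonal conjugation, the linear system \cite{Sh} for \eqref{1.1} is of the form \eqref{1.2}, with $n=2$, $a_1=0$, $r_1=1$, $r_\infty=2$ and $x=te^{i\phi}$. While $y$, $1/y$, $y'$ are bounded, we are in a cheese-like domain, and the curve is
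\[
9\mu^2=-e^{2i\phi}(\lambda^2-E\lambda^{-2}+4\lambda^{-4})+O(t^{-1}),\qquad E=(y'/y)^2+4y+y^{-2}.
\]
Thus, for every solution of \eqref{1.1}, $E$ tends there to a continuous function of $\phi$, locally uniformly in $\phi\in\RR$. Each value of this function is either the modulus $A_\phi$ of \cite{Sh} or a root of $E^3=108$, and Theorem \ref{thm2} decides which.
\end{exa}

\begin{exa}
For $m=0$, $r_\infty=3$ we have the second Painlev\'e equation if $n=2$. For general $n$ the theorems concern $n$-sheeted curves of genus up to $(n-1)^2$.
\end{exa}

\section{WKB analysis}\label{sc3}

In Sections \ref{sc3}--\ref{sc6} we consider sequences $t=t_k\to\infty$, $s_k\to s_0$ with $t_k\cdot s_k\notin\mathcal P$. We pass to subsequences freely and often omit $k$.

A \emph{frame} on an open set $U\subset\mathbb{P}^1$ is a matrix $Y=G\Psi$, where $G$ is holomorphic and invertible on $U$, including at the poles. Its \emph{coefficient} is $t^{-1}Y'Y^{-1}$. Convergence of coefficients means locally uniform convergence away from the limit poles. By the maximum principle, they then converge everywhere once the poles are cleared.

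\subsection{WKB solutions}
Let frames $Y_k$ have coefficients $B_k\to B$. Near a point where $B$ has distinct eigenvalues, or near an irregular pole, choose holomorphic invertible eigenvector matrices $H_k\to H$ with $\diag(H_k^{-1}H_k')=0$. Let $\Xi_k=\diag(\Xi_{ki})$ consist of primitives of the eigenvalues of $B_k$. The following is classical (cf.\ \cite{Wa}).

\begin{prop}\label{wkb}
$(1)$ Near a point where $B$ is holomorphic with distinct eigenvalues, $Y_k=H_kX_ke^{t\Xi_k}C_k$ with $C_k$ constant and $X_k=I+O(t^{-1})$. The neighbourhood depends only on the eigenvalues of $B$.

$(2)$ Near an irregular pole, the constants in $\Xi_k$ can be chosen so that, for each $\theta$ regular for $s_0$,
\[
Y_kC_{\nu\theta}=H_kX_k^\theta e^{t\Xi_k},\qquad X_k^\theta=I+O(t^{-1})
\]
in a half-plane $\re(e^{-i\theta}z_\nu^{r_\nu})\ge R$ with $R$ independent of $k$. Moreover $t\Xi_k-T_\nu$ is holomorphic at the pole.
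\end{prop}

\begin{proof}
The matrix $HXe^{t\Xi}$ is a solution if $X'=t[\Xi',X]-H^{-1}H'X$. Write this as an integral equation, integrating the $(i,j)$ entry, $i\neq j$, along paths on which $\re(\Xi_i-\Xi_j)$ decreases at a rate bounded below. The integral operator has norm $O(t^{-1})$ into off-diagonal entries. Into diagonal entries it is bounded and involves only off-diagonal entries of $X$. Its square therefore has norm $O(t^{-1})$, and $X=I+O(t^{-1})$.

In (1), use a thin rhombus of generic direction, and segments issuing from its two acute vertices.

In (2), use the variable $\zeta=z_\nu^{r_\nu}$ and lines parallel to the boundary of the half-plane. These have the required property because $\theta$ is regular, and $H^{-1}dH/d\zeta\ll|\zeta|^{-1-1/r_\nu}$ is integrable on them. We have $X\to I$ at infinity; for diagonal entries, note that the integral over a whole line vanishes by Cauchy's theorem. The uniqueness of $\Psi_{\nu\theta}$ gives the assertion.
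\end{proof}

\subsection{Local frame around a pole}
Draw the rays $r_\nu\arg z_\nu=\theta$ for the values $\theta$ singular for $s_0$. Each sector between them has its matrix $C_{\nu\theta}$, and each ray has its Stokes matrix $S$.

\begin{lem}\label{local}
Let $T$ be diagonal, with $T-T_\nu$ holomorphic in $R\le|z_\nu|\le\infty$. Suppose that $e^TSe^{-T}=I+O(\varepsilon e^{-|z_\nu|})$ for $|z_\nu|\ge R$ in fixed thin sectors about the rays. If $\varepsilon$ is small, there is a frame on $|z_\nu|>2R$ given in each sector by
\[
L=Ne^TC_{\nu\theta}^{-1},\qquad N=I+O(\varepsilon),\quad N(a_\nu)=I.
\]
It depends holomorphically on any parameters in $T$.
\end{lem}

\begin{proof}
The Riemann--Hilbert problem for $N$ with jumps $e^TSe^{-T}$ on the rays is solved by a Neumann series (cf.\ \cite[Chapter 8]{FIKN}). The estimate holds up to the rays because the jumps are analytic. The matrices $\Psi C_{\nu\theta}e^{-T}$ have the same jumps and an invertible limit at the pole. Hence $\Psi L^{-1}$ is holomorphic and invertible.
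\end{proof}

\section{An a priori estimate}\label{sc4}

Put $f=(1,\dots,1)\Psi$. Its entries are linearly independent, by their behaviour at $\infty$. The matrix with rows $f,t^{-1}f',\dots,t^{1-n}f^{(n-1)}$ equals $G\Psi$, where $G$ is rational of bounded degree and $\det G\not\equiv0$. Hence the entries of $f$ are annihilated by an operator
\begin{equation}\label{4.1}
\partial^n+tb_1\partial^{n-1}+\dots+t^nb_n,\qquad\partial=d/d\lambda,
\end{equation}
in which the $b_j$ are rational of bounded degree.

\begin{prop}\label{apriori}
For a fixed solution, the $b_j$ converge along a subsequence to rational functions, locally uniformly outside a finite set.
\end{prop}

\begin{proof}
The Stokes matrices are fixed, so Lemma \ref{local} applies with $T=T_\nu$. At a Fuchsian pole take $L=e^{T_\nu}C_\nu^{-1}$. For a large fixed $R$ we thus have, at every pole, a frame $L$ on $|z_\nu|\ge R$ with $\log\|L^{\pm1}\|\ll t$ when $R\le|z_\nu|\le4R$ and $\arg z_\nu$ is bounded.

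Let $W_p=f\wedge f'\wedge\dots\wedge f^{(p-1)}$. The vector $W_p(\wedge^pL)^{-1}$ is single-valued in $|z_\nu|\ge R$, with only a pole of bounded order at $a_\nu$. By the maximum principle,
\begin{equation}\label{4.2}
\max_{R\le|z_\nu|\le4R}|W_p|\le e^{O(t)}\max_{|z_\nu|=R}|W_p|,
\end{equation}
where $\arg z_\nu$ ranges over a fixed interval of length $2\pi$.

Use the limit positions of the poles to define the region $\{|z_\nu|<3R\text{ for all }\nu\}$. On its universal covering take a compact set $\mathcal K$ projecting onto $\{|z_\nu|\le2R\text{ for all }\nu\}$. The functions $t^{-1}\log(|W_p|/\max_{\mathcal K}|W_p|)$ are subharmonic and have maximum $0$ on $\mathcal K$. They are locally uniformly bounded above, by \eqref{4.2} and because the monodromy is fixed. By the compactness theorem for subharmonic functions, no subsequence tends to $-\infty$ on a disc. So, for a small fixed disc $\Delta$,
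\[
\max_{4\Delta}|W_p|\le e^{O(t)}\max_\Delta|W_p|.
\]

Multiply $f$ by a unitary matrix, and let $\omega_p$ be the Wronskian of the first $p$ entries, with $\omega_0=1$. We can arrange $\max_\Delta|\omega_p|\gg\max_\Delta|W_p|$ for all $p$. Indeed, given unit vectors in the spaces $\wedge^p\CC^n$, a generic unitary matrix makes all their first coordinates nonzero, and compactness makes the bound uniform.

By the Poisson--Jensen formula, $\omega_p$ has $O(t)$ zeros $c$ in $3\Delta$, and
\[
\omega_p'/\omega_p=\sum(\lambda-c)^{-1}+O(t)\quad\text{on }2\Delta,
\]
with a holomorphic remainder. The operator \eqref{4.1} equals $(\partial-\beta_n)\cdots(\partial-\beta_1)$, where $\beta_p=(\log(\omega_p/\omega_{p-1}))'$. Thus $t^jb_j$ is a polynomial of weight $j$ in the derivatives $\beta_p^{(i)}$, where $\beta_p^{(i)}$ has weight $i+1$. It follows that on $\Delta$
\[
|b_j|^{1/j}\ll1+t^{-1}\sum|\lambda-c|^{-1},
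\]
the sum now running over the zeros of all the $\omega_p$. The integral of the right-hand side over $\Delta$ is bounded.

Finally, write $b_j$ as a constant times a quotient of two polynomials of norm $1$. We may assume that the polynomials converge, and then the constants are bounded.
\end{proof}

\section{Limits of the isomonodromy deformation}\label{sc5}

In this section the solution may depend on $k$, except in Corollary \ref{cheese}.

\subsection{Models}
Cover $\mathbb{P}^1$ by a small disc $U_1$ free from poles and the exterior $U_0$ of a smaller concentric disc. A \emph{model} is a sequence of frames $Y_{k,j}$ on $U_j$ $(j=0,1)$ such that the coefficients $B_{k,j}$ converge to limits $B_j$, and $g_k=Y_{k,0}Y_{k,1}^{-1}$ converges to an invertible matrix $g$. We may shrink the $U_j$ slightly. We have
\begin{equation}\label{5.1}
B_{k,0}\,g_k=g_kB_{k,1}+t^{-1}g_k'.
\end{equation}
So the limit is a vector bundle $E$, glued by $g$, with a meromorphic endomorphism $B$. Each $g_k$ defines the trivial bundle, hence $\deg E=0$. The model is \emph{semistable} if $E$ has no $B$-invariant subbundle of positive degree.

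\begin{prop}\label{model}
If the $b_j$ converge as in Proposition \ref{apriori}, then a subsequence has a model.
\end{prop}

\begin{proof}
Let $\zeta$ be a bounded M\"obius coordinate on $U_j$. Multiply the matrix $G$ of Section \ref{sc4} by the monic polynomial in $\zeta$ that clears its poles in $U_j$. If the result is singular at $\zeta=c$, it is annihilated there on the left by an orthogonal projector $\pi$ of rank one. It is then divisible on the left by $I-\pi+(\zeta-c)\pi$.

After boundedly many divisions we get $G=R_jG_j$, with $G_j$ holomorphic and invertible on $U_j$. The points and projectors defining $R_j$ lie in compact sets. So we may assume that $R_j^{\pm1}$ converge outside a finite set.

Put $Y_{k,j}=R_j^{-1}G\Psi$. The coefficient of $G\Psi$ is the companion matrix of the $b_j$. Hence $B_{k,j}$ and $g_k^{\pm1}$ converge outside a finite set. The maximum principle removes the exceptional points other than the limit poles.
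\end{proof}

\begin{prop}\label{semistable}
If a model exists, then a subsequence has a semistable model.
\end{prop}

\begin{proof}
Suppose that the model is not semistable. Among the invariant subbundles with the greatest slope $\varrho=\deg/\mathrm{rank}$, let $E_1$ have the greatest rank $p$. All invariant subsheaves of $E_2=E/E_1$ then have slope less than $\varrho$. We construct a model with lexicographically smaller $(\varrho,p)$. This suffices, since $n!\varrho$ is a nonnegative integer.

After fixed changes of frame, $g$ and the $B_j$ are block upper triangular, the first block belonging to $E_1$. Shrink the $U_j$ so that convergence is uniform up to the boundary, and fix a concentric circle $\Gamma\subset U_0\cap U_1$.

For bounded holomorphic matrices $h_j$ on $U_j$, multiply $Y_{k,j}$ on the left by $\left(\begin{smallmatrix}I&0\\h_j&I\end{smallmatrix}\right)$. Let $\Phi_k(h)$ be the resulting pair of lower left blocks $(g_k^{21},B_{k,1}^{21}|_\Gamma)$, in the Banach space $H^\infty(U_0\cap U_1)\times C(\Gamma)$. The quadratic maps $\Phi_k$ converge to a map that vanishes at $0$ and has the derivative
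\[
\mathcal D h=(h_0g^{11}-g^{22}h_1,\ \ h_1B_1^{11}-B_1^{22}h_1).
\]
The first component is a \v{C}ech differential, hence a Fredholm operator. Let $\mathcal H$ be a finite-dimensional complement of its range. Then the range of $\mathcal D$ is closed and has a closed complement $\mathcal N\subset\mathcal H\times C(\Gamma)$. The implicit function theorem gives $h^{(k)}\to0$ with $\Phi_k(h^{(k)})\in\mathcal N$.

Make these changes of frame, and put $\varepsilon_k=\|\Phi_k(h^{(k)})\|$, so that $\varepsilon_k\to0$. For large $k$ we have $\varepsilon_k>0$. Otherwise the trivial bundle would have a subbundle of degree $\deg E_1>0$.

The lower left block of \eqref{5.1} shows that $B_{k,0}^{21}$ and $B_{k,1}^{21}$ bound each other on compact subsets of $U_0\cap U_1$, up to $O(\varepsilon_k)$. Thus both are $O(\varepsilon_k)$ on $\Gamma$. By the maximum principle each is $O(\varepsilon_k)$ on its own side of $\Gamma$, with the poles cleared. The same comparison extends this bound to compact subsets of $U_j$.

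Now multiply both frames by $\diag(\varepsilon_kI_p,I_{n-p})$. By Montel's theorem and $\dim\mathcal H<\infty$, a subsequence is a model. Its limit is block lower triangular, so it is an extension
\[
0\to E_2\to\tilde E\to E_1\to0
\]
of bundles with endomorphisms. Its lower left blocks give a unit vector of $\mathcal N$. A splitting would put this vector in the range of $\mathcal D$; the matrices $h_j$ of a splitting are bounded because $h_0g^{11}-g^{22}h_1$ is. So the extension does not split.

An invariant subbundle of $\tilde E$ has slope at most $\varrho$. Equality forces it to inject into $E_1$. If it also had rank $p$, it would map isomorphically onto $E_1$ and split the extension. Hence $(\varrho,p)$ has decreased.
\end{proof}

\subsection{The limit flow}
Take a semistable model, and small discs about the poles lying in $U_0\setminus\overline{U_1}$. Define a bundle $E(\sigma)$ by regluing these discs. If $\psi$ is the coordinate vector of a section on $U_0$, its new coordinate vector on the disc about $a_\nu$ is
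\begin{equation}\label{5.2}
e^{P_\nu}H^{-1}e^{-\alpha_\nu B_0}\psi .
\end{equation}
Here $H$ is as in Section \ref{sc3}, and $H=I$ at a Fuchsian pole. The bundle $E(\sigma)$ has degree $0$ and carries the endomorphism $B$. The set $Z$ where it is nontrivial is analytic.

\begin{lem}\label{nonvanish}
$Z\ne\CC^d$.
\end{lem}

\begin{proof}
Vary only $P_\infty=\lambda\diag(x_1,\dots,x_n)$, and suppose that all the bundles $E(x)$ so obtained are nontrivial. Each has a nonzero section $\psi$ vanishing at $\infty$. On some open set of $x$ the space of such sections has constant dimension, and there we choose $\psi$ holomorphic in $x$.

Regard $\psi$ as a section of $E$ over $\CC$, and put $\varphi=e^{P_\infty}H^{-1}\psi$. Let $J=\{i\mid\varphi_i\not\equiv0\}$. For $i\in J$ write $\varphi_i=c_i(x)\lambda^{-m_i}+\cdots$, where $m_i\ge1$ and $c_i\not\equiv0$. Fix $x$ with all $c_i(x)\neq0$. With $E_{ii}$ the matrix unit,
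\[
e^{P_\infty}H^{-1}\partial_{x_i}^{m_i}\psi=(\partial_{x_i}-\lambda E_{ii})^{m_i}\varphi .
\]
This vector is holomorphic at $\infty$, with value $\pm c_i(x)e_i$, and its components outside $J$ vanish identically.

The sections $\partial_{x_i}^{m_i}\psi$, $i\in J$, therefore generically span a subbundle of $E(x)$ which, near $\infty$, is the sum of the eigenlines indexed by $J$. It is invariant by analytic continuation. It is generically generated by global sections and contains the section $\psi$, which vanishes at $\infty$. Hence its degree is positive. Regluing by $e^{P_\infty}$ does not change the degree of an invariant subbundle, so this contradicts semistability.
\end{proof}

\begin{prop}\label{flow}
For a semistable model there are diagonal matrices $D_k$ such that \eqref{2.5} holds outside $Z$, where $B(\sigma)$ is a meromorphic solution of \eqref{2.3}. If the model consists of global frames $D_k\Psi$ with $D_k$ diagonal, then these $D_k$ can be used.
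\end{prop}

\begin{proof}
Let $\sigma$ be bounded and $Y=Y_{k,0}$. At an irregular pole apply Proposition \ref{wkb} (2) for finitely many $\theta$. It gives $e^{t\Xi}Se^{-t\Xi}=I+O(t^{-1})$ in thin sectors about the singular rays, for $|z_\nu|\ge R$ with $R$ large. The nonzero off-diagonal entries are constant multiples of exponentials $e^{t(\Xi_i-\Xi_j)}$ that decay in these sectors. They are therefore
\[
O\bigl(t^{-1}\exp(-ct(|z_\nu|^{r_\nu}-R^{r_\nu}))\bigr),\qquad c>0.
\]
So Lemma \ref{local} applies with $T=t\Xi+P_\nu$ and $\varepsilon\ll t^{-1}$. It yields a frame $L$ for the exponent $tQ_\nu+P_\nu$, and
\[
LY^{-1}=Ne^{P_\nu}(X_k^\theta)^{-1}H_k^{-1}\to e^{P_\nu}H^{-1}
\]
on an annulus about the pole. At a Fuchsian pole put $L=Y$.

In both cases $L(\lambda-\alpha_\nu/t)$ is a frame near the pole for the time $t\cdot(s_k+\sigma/t)$. Away from the poles the old frames are still frames, since the monodromy is unchanged. Also $Y(\lambda-\alpha_\nu/t)Y(\lambda)^{-1}\to e^{-\alpha_\nu B_0}$. Thus the transition matrices are holomorphic in $\sigma$ and tend to those of $E(\sigma)$ in \eqref{5.2}.

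Finding a global frame is now a Riemann--Hilbert problem on disjoint circles. Its Fredholm operator converges in norm, and the limit is invertible for $\sigma\notin Z$. So, for large $k$, the solutions normalised by $I$ at $\infty$ exist and converge locally uniformly outside $Z$. Their limit is meromorphic in $\sigma$.

By Liouville's theorem the global frame is $D_k\Psi$, where $D_k=\exp(t\Xi_k-T_\infty)|_{\lambda=\infty}$ is independent of $\sigma$. This identification is first made off $\mathcal P$, and then shows that $A$ has no pole at the points considered. The coefficients of the global frames converge, which is \eqref{2.5}. Passing to the limit in \eqref{2.1} gives \eqref{2.3}. For the last assertion take $H_k(\infty)=I$.
\end{proof}

Suppose that the left-hand side of \eqref{2.5} is holomorphic in a fixed ball. Then it converges throughout the ball, by the maximum principle on small circles avoiding $Z$. We use this in the next two corollaries.

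\begin{cor}\label{paths}
Given $K$ and positive $M,\delta,\rho$, there is $M_1$ with the following property. Let $t\ge M_1$, $s\in K$, and let a solution satisfy $\|DA(t,s)D^{-1}\|\le M$ with $D$ diagonal. Consider $DA(t,s+\sigma/t)D^{-1}$.

$(1)$ Every ball of radius $1/3$ in $|\sigma|\le\rho$ contains a point where its norm is at most $M_1$.

$(2)$ Every point of $|\sigma|\le\rho$ at distance at least $\delta$ from its poles is joined to $0$ by a path of length at most $M_1$ on which its norm is at most $M_1$.
\end{cor}

\begin{proof}
For a sequence of counterexamples, the frames $D_k\Psi$ give a model with $E$ trivial. Apply Proposition \ref{flow}, noting that $\CC^d\setminus Z$ is connected and contains $0$.
\end{proof}

Conversely, a bound on $\|DAD^{-1}\|$ keeps a point at a definite distance from the poles, by Cauchy's existence theorem for \eqref{2.1}.

\begin{cor}\label{cheese}
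Fix a solution and $K$.

$(1)$ There is $\delta_0>0$ such that, for large $t$ and $s\in K$, the ball $|\sigma|\le1$ contains a point at distance at least $\delta_0$ from the poles.

$(2)$ In $\mathcal C(K,\delta)$ there are diagonal $D$ with $\|DAD^{-1}\|\ll1$ and $\log\|D^{\pm1}\|\ll t$.
\end{cor}

\begin{proof}
Propositions \ref{apriori}, \ref{model}, \ref{semistable} and \ref{flow} give \eqref{2.5} along a subsequence of any sequence. (If $t_k\cdot s_k\in\mathcal P$, first move $s_k$ by $o(1/t_k)$.) Arguing by contradiction, we obtain (1), and also a bound $\|DAD^{-1}\|\le M$ with some diagonal $D$.

To control $D$, we join $(t,s)$ to a bounded region by a \emph{chain} of points
\begin{equation}\label{5.3}
(j,\,s+\sigma_j/j),\qquad j=t,\ t-1,\ t-2,\dots,\qquad|\sigma_j|\le1,\quad\sigma_t=0.
\end{equation}
By (1) these points may be taken in one cheese-like domain, with the least $j$ in a fixed bounded interval. Let $M$ be a bound for this domain. Consecutive points are at bounded distance in the fast variables. By Corollary \ref{paths}, a matrix $D$ giving the bound $M$ at one point gives a fixed bound $M_1\ge M$ at the next.

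Now suppose that $\|A\|\le M_1$ and $\|DAD^{-1}\|\le M$. Order the moduli of the diagonal entries of $D$, and reduce to $M_1/M$ every ratio of consecutive ones that exceeds $M_1/M$. The bound $M$ survives, because each entry of $A$ is now multiplied either by no more than before or by at most $M/M_1$. So at each step of the chain the bound $M$ is restored by changing $D$ by a bounded factor. There are $O(t)$ steps, and $A$ is bounded at the first point.
\end{proof}

\section{Harmonic filtrations}\label{sc6}

For semi-filtrations $\ell_1,\dots,\ell_n$ and $\xi\in\RR^n$, put $u^\xi=\max_i(\xi_i+\ell_i)$, and suppose that these are filtrations. Clearly $\deg u^\xi$ is Lipschitz in $\xi$.

\begin{lem}\label{convex}
The function $\deg u^\xi$ is convex. If it is affine on a segment, then any basis $(v_j)$ adapted at both ends is adapted on the whole segment, and each $u^\xi(v_j)$ is affine there.
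\end{lem}

\begin{proof}
Take a basis adapted at both ends of a segment. Each $u^\xi(v_j)$ is convex. Their sum is at least $\deg u^\xi$, with equality at the ends. Both assertions follow.
\end{proof}

We shall use the following observation twice. At a Fuchsian pole the residue of $B$ is nilpotent, so $\mu_i\ll|\lambda-a_\nu|^{-1+1/n}$. Hence a single-valued function with gradient $O(\max_i|\mu_i|)$ is bounded near every point of $\mathcal E$ other than the irregular poles.

\subsection{Existence}
\begin{prop}\label{exist}
For a fixed solution, suppose that $D_kA(t_k,s_k)D_k^{-1}\to B$ with $\log\|D_k^{\pm1}\|\ll t_k$. Put $Y_k=D_k\Psi$. Then $\Sigma(B)$ is a spectral curve for $s_0$, and
\begin{equation}\label{6.1}
u_\lambda(v)=\lim t_k^{-1}\log|Y_k(\lambda)v|
\end{equation}
is a harmonic filtration over it. The limit is taken along any nonprincipal ultrafilter.
\end{prop}

\begin{proof}
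The first assertion holds because $\Theta_\nu/t\to0$. Proposition \ref{wkb} (2) at $\infty$ gives $\log\|Y_k^{\pm1}\|\ll t$ at one point. Gronwall's inequality extends this to compact sets of the universal covering. So $u_\lambda$ is a filtration of $V_\lambda$. Put
\[
\mathfrak d(\lambda)=\deg u_\lambda-\lim t^{-1}\log|\det Y_k(\lambda)| .
\]
This function is single-valued, since the monodromy is fixed. We show that it vanishes.

Near a point outside $\mathcal E$, write $Y_k=H_kX_ke^{t\Xi_k}C_k$, with bounded $\Xi_k$ chosen so that $\det C_k=1$. Put
\[
\xi_i(\lambda)=\lim\re\Xi_{ki}(\lambda),\qquad\ell_i(v)=\lim t^{-1}\log|(C_kv)_i| .
\]
Then $u_\lambda=u^{\xi(\lambda)}$ and $\mathfrak d=\deg u^\xi-\sum\xi_i$. By Lemma \ref{convex}, $\mathfrak d$ is a convex function of harmonic functions, hence subharmonic.

Near an irregular pole, Proposition \ref{wkb} (2) shows that the columns of $C_{\nu\theta}$ are adapted, with weights $\lim\re\Xi_{ki}$. Hence $\mathfrak d=0$ there. Near the other points of $\mathcal E$ it is bounded, by the observation above. A bounded subharmonic function on $\mathbb{P}^1\setminus\mathcal E$ is constant, so $\mathfrak d\equiv0$.

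Return to the local representation. Take two points $\lambda_1,\lambda_2$ and a basis $(v_j)$ adapted at both. The determinant of the matrix $((C_kv_j)_i)$ is a nonzero constant. Expanding it, we can order the basis so that $\sum\ell_i(v_i)\ge0$. At each of the two points,
\[
\sum\xi_i=\deg u=\sum u(v_i)\ge\sum(\xi_i+\ell_i(v_i))\ge\sum\xi_i .
\]
Therefore
\begin{equation}\label{6.2}
u_\lambda(v_i)=\xi_i(\lambda)+\ell_i(v_i)\qquad\text{for }\lambda=\lambda_1,\lambda_2 .
\end{equation}

Choose $\lambda_1$ so that the finitely many numbers $\xi_i(\lambda_1)+c$, with $c$ a finite value of $\ell_i$, are distinct for distinct pairs $(i,c)$. This is possible because no $\xi_i-\xi_j$ with $i\neq j$ is constant. The weights at $\lambda_1$ then determine the numbers $c_i=\ell_i(v_i)$, which are thus independent of $\lambda_2$. By \eqref{6.2}, the weights at every $\lambda_2$ are $w_i=\xi_i+c_i$. Replacing $\ell_i$ by $\ell_i-c_i$ gives (H1). Property (H2) follows from the description near the irregular poles given above.
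\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{unique}
Let $u$ and $\tilde u$ be harmonic filtrations for the same monodromy data, over spectral curves $\Sigma$ and $\tilde\Sigma$ for $s$. Then $\Sigma=\tilde\Sigma$. If this curve is irreducible, $u-\tilde u$ is constant.
\end{prop}

\begin{proof}
Take a common adapted basis $(v_j)$ at $\lambda$, and let $\rho_p(\lambda)$ be the sum of the $p$ largest differences $u_\lambda(v_j)-\tilde u_\lambda(v_j)$. A filtration induces one on $\wedge^pV$, for which wedge products of an adapted basis are adapted and weights add. In these terms
\[
\rho_p=\max_{0\ne\omega\in\wedge^pV}\bigl(u(\omega)-\tilde u(\omega)\bigr),
\]
so $\rho_p$ is well defined. It is enough to take this maximum over a basis adapted to $\tilde u$.

Locally, (H1) gives $u=u^\xi$ with $\xi=(w_i(\lambda))$. Let $\mathcal W$ be the convex hull of these points $\xi$. The convex function $\deg u^\xi-\sum\xi_i$ vanishes at them, hence is nonpositive on $\mathcal W$. By the maximum principle for harmonic functions, the points lie in the relative interior of $\mathcal W$. So this convex function vanishes on all of $\mathcal W$. Define $\tilde{\mathcal W}$ in the same way.

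Along a segment in $\mathcal W\times\tilde{\mathcal W}$, Lemma \ref{convex} gives each of the two filtrations a fixed adapted basis with affine weights. If $\omega$ is a wedge product from the second basis, then $u(\omega)$ is convex and $\tilde u(\omega)$ is affine. Thus $\rho_p$ is a convex function on $\mathcal W\times\tilde{\mathcal W}$, and it is clearly Lipschitz. Hence $\rho_p(\lambda)$ is subharmonic outside a finite set.

It is bounded near the irregular poles by (H2), and near the other exceptional points by the observation above. So every $\rho_p$ is constant, and the differences $u_\lambda(v_j)-\tilde u_\lambda(v_j)$ form a set independent of $\lambda$.

At each point, then, $\tilde w_i$ equals some $w_j$ plus one of finitely many constants. By analyticity one such equality holds identically, and $\tilde\mu_i=\mu_j$. The sheets $\tilde\mu_i$ are distinct, so $\tilde\Sigma=\Sigma$.

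If $\Sigma$ is irreducible, $w-\tilde w$ is a constant $c$. By (H2) all the differences equal $c$ near $\infty$, and hence everywhere. This means $u=\tilde u+c$.
\end{proof}

\section{Proofs of the main theorems}\label{sc7}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}
Fix $s_0$. By Corollary \ref{cheese} (1), there are sequences $(t_k,s_k)\to(\infty,s_0)$ in a cheese-like domain. By Corollary \ref{cheese} (2), every such sequence has a subsequence satisfying the hypothesis of Proposition \ref{exist}. The limit curve therefore carries a harmonic filtration and satisfies \eqref{2.4}. By Proposition \ref{unique} it is independent of the sequence and of $\delta$. Call it $\Sigma_{s_0}$. Theorem \ref{thm2} follows.

Since arbitrary $s_k\to s_0$ are allowed, a diagonal argument with the uniform constant $\delta_0$ shows that $\Sigma_s$ is continuous. For the same reason the convergence is uniform in $\mathcal C(K,\delta)$. This proves Theorem \ref{thm1} (1).

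Convergence \eqref{2.5} was obtained in the proof of Corollary \ref{cheese}. For $\sigma\notin Z$ the points $(t_k,s_k+\sigma/t_k)$ lie in a cheese-like domain. Hence $\Sigma(B(\sigma))=\Sigma_{s_0}$, which proves (2). \qed

\subsection{Proof of Theorem \ref{thm3}}
Take any sequence $(t_k,s_k)\to(\infty,s_0)$ as in Proposition \ref{exist}. By Theorem \ref{thm2}, the filtration \eqref{6.1} is independent of the sequence, up to a constant. Take the arcs of $\gamma$ so short that each lies over a neighbourhood from Proposition \ref{wkb} (1). This condition depends only on $\Sigma_{s_0}$.

Suppose that the weights at $\lambda$ are distinct and that $u_\lambda(v)=w_i(\lambda)$. By continuity $u(v)=w_i$ near $\lambda$. For $j\ne i$, the function $\xi_j+\ell_j(v)-w_i$ is then nonpositive, and is either $-\infty$ or harmonic and nonconstant. So it is negative. We conclude:
\begin{equation}\label{7.1}
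\text{the maximum defining $u^{\xi(\lambda)}(v)$ is attained only at the index $i$.}
\end{equation}
In particular, when the weights at $\lambda_1,\lambda_2$ are distinct, the vector $v_i$ in \eqref{6.2} has weight $w_i$ at both points. Thus the sections required in Section \ref{ssc2.3} exist. Fix any choice of them, and let $\chi_\gamma$ be the resulting number.

Put $\tilde l=l\exp(\int lr'\,d\lambda)$ along $\gamma$, where $l,r$ now refer to $D_kAD_k^{-1}$. This conjugation does not affect \eqref{2.6}. On an arc lying on the sheet $i$, $\tilde l$ is a constant multiple of the $i$-th row of $H_k^{-1}$.

By \eqref{7.1}, at both ends of the $j$-th arc the $i$-th component of $e^{t\Xi_k}C_kv_j$ is exponentially larger than the others, along the ultrafilter. Hence
\[
\frac{(\tilde lY_kv_j)(p_j)}{(\tilde lY_kv_j)(p_{j-1})}
=\exp\Bigl(t\int_{p_{j-1}}^{p_j}\mu\,d\lambda\Bigr)\bigl(1+O(t^{-1})\bigr).
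\]
Replacing $v_j$ by $v_{j+1}$ at $p_j$ causes an exponentially small relative error. The same holds for replacing $v_N$ by $\chi_\gamma v_1$ at $p_N$. The product of these relations is \eqref{2.6}, along the ultrafilter.

If \eqref{2.6} failed in every neighbourhood of $s_0$, there would be a sequence on which $t$ times the error tends to infinity. This contradicts what we have just proved.

Formula \eqref{2.6} shows that $\chi_\gamma$ is independent of the choices. An automorphism of $\CC$ fixing the monodromy data sends $u$ to a harmonic filtration with the same weights, hence to itself. It sends the $v_j$ to another admissible choice, so it fixes $\chi_\gamma$. Therefore $\chi_\gamma$ lies in the field generated by the data. \qed

\subsection{Proof of Theorem \ref{thm4}}
The form $\eta$ in \eqref{2.2} depends continuously on the times and the spectral curve. Let $\eta_s$ be its value on $\Sigma_s$. Put $\mathbf q=(0,Q_\nu)_\nu\in\CC^d$, so that $F(s)=\frac12\re\eta_s(\mathbf q)$.

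Use the chain \eqref{5.3}. In the fast variables, the step from $j$ to $j+1$ is $\mathbf q+\sigma_{j+1}-\sigma_j+O(1/j)$. Integrate \eqref{2.2} along a path from Corollary \ref{paths}. By Theorem \ref{thm1}, the increment of $\log|\tau|$ is
\[
j\re\eta_s(\mathbf q+\sigma_{j+1}-\sigma_j)+o(j),
\]
uniformly for $s\in K$. On summing by parts, the $\sigma_j$ contribute $O(t)$. Hence $f_t(s)=t^{-2}\log|\tau(t\cdot s)|$ tends to $F(s)$ uniformly in $\mathcal C(K,\delta)$.

For an arbitrary sequence as in Theorem \ref{thm1} (2), apply the maximum principle on a circle about $\sigma=0$ that avoids $Z$. This gives $\limsup f_t\le F$ locally uniformly. The plurisubharmonic functions $f_t$ are therefore relatively compact in $L^1_{\mathrm{loc}}$, and every plurisubharmonic limit $f$ satisfies $f\le F$.

On the other hand, each $s$ is a limit of points $s_t$ with $f_t(s_t)\to F(s)$, by Corollary \ref{cheese} (1). The mean value inequality then gives $f(s)\ge F(s)$. So $f=F$. The last assertion is the Poincar\'e--Lelong formula. \qed

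\section{Uniqueness for the Boutroux equations}\label{sc8}

We prove Theorem \ref{thm5} at a point $s_0$.

\subsection{General solutions}
At a given time, consider all initial values: the matrix $A$ together with the constant terms of the $\hat\Phi_\nu$, the exponents $\Theta_\nu$ being free. They form a complex manifold on which the monodromy data are holomorphic. It is connected, being the image of the connected space of exponents and invertible jets of the $\hat\Phi_\nu$.

Suppose that a relation among the data holds on an open set of initial values. By the flow it holds on open sets at all nearby times, hence for all initial values at these times, hence for every solution. So the solutions that are not general lie in countably many proper analytic subsets. In particular, every open set of initial values contains a general solution.

The data of two general solutions satisfy the same relations over $\mathbb{Q}$. Hence an automorphism of $\CC$ maps one set of data to the other. It carries a harmonic filtration to a harmonic filtration with the same functions $w_i$, since (H1) and (H2) involve $V$ only through its subspaces. By Theorem \ref{thm2} the two solutions have the same curve.

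\subsection{Nondegenerate curves}
Let $\Sigma=\Sigma(B)$ be a nondegenerate spectral curve for $s_0$ satisfying \eqref{2.4}. Conjugate $B$ so that its leading coefficient at $\infty$ is diagonal, in the prescribed order. Fix finitely many paths $\gamma$ in $\Sigma^\circ$ that generate the homology of the compact Riemann surface of $\Sigma$.

\begin{lem}\label{rigid}
There is a bounded neighbourhood $\mathcal U$ of $\Sigma$ such that every system \eqref{1.2} with $s$ near $s_0$ and $\Sigma(A)\in\mathcal U$ satisfies
\[
|\Sigma(A)-\Sigma|\ll|s-s_0|+t^{-1}\max_\nu|\Theta_\nu|+\max_\gamma\Bigl|\re\oint_\gamma\mu\,d\lambda\Bigr|,
\]
where the integrals are taken on $\Sigma(A)$.
\end{lem}

\begin{proof}
Otherwise there are systems with $\varepsilon_k=|\Sigma(A_k)-\Sigma|\to0$ for which the right-hand side is $o(\varepsilon_k)$. Put $f=\det(\mu-B)$. We may assume that $(\det(\mu-A_k)-f)/\varepsilon_k\to\dot f\ne0$, where $\dot f$ has degree less than $n$ in $\mu$. Then $(\mu^{(k)}-\mu)\,d\lambda/\varepsilon_k$, with $\mu^{(k)}$ the eigenvalue of $A_k$, tends to the nonzero differential $-\dot f\,d\lambda/f_\mu$ on $\Sigma$.

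This differential is holomorphic away from the poles, because $\Sigma$ is smooth there. It is holomorphic over an irregular pole, because the principal parts of the eigenvalue differentials differ by $o(\varepsilon_k)$.

At a Fuchsian pole use $\zeta=\lambda-a_\nu$, $\tilde\mu=\zeta\mu$ and $\tilde f=\zeta^nf$. The eigenvalues of the residues of $A_k$ are $o(\varepsilon_k)$. Hence $\zeta^n\dot f$, as a function of $(\zeta,\tilde\mu)$, is divisible by $\zeta$. The differential equals $-\zeta^{n-1}\dot f\,d\zeta/\tilde f_{\tilde\mu}$, and is holomorphic by smoothness.

We have found a nonzero holomorphic differential with purely imaginary periods, which is impossible.
\end{proof}

For $\Sigma(A)\in\mathcal U$ put
\[
I_\gamma=\re\oint_\gamma(t\mu-lr')\,d\lambda .
\]
The term $\re\oint lr'\,d\lambda$ is continuous in $A$ and invariant under conjugation. So it is bounded when some $DAD^{-1}$ is bounded. If a solution has $\Sigma_{s_0}=\Sigma$, then Theorem \ref{thm3} gives $\re\oint_\gamma\mu\,d\lambda\ll t^{-1}$. Lemma \ref{rigid} now proves the last assertion of Theorem \ref{thm5}.

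It remains to find an open set of initial values with $\Sigma_{s_0}=\Sigma$. Write $|A|_*=\inf_D\|DAD^{-1}\|$, the infimum being over diagonal $D$.

\begin{lem}\label{return}
There is $M$ such that, for each $M_1$, the following holds when $t$ is large enough and $s$ is close enough to $s_0$. If a solution has $|A(t,s)|_*\le M_1$ and $\Sigma(A(t,s))\in\mathcal U$, then $|A(t,s+\sigma/t)|_*<M$ for some $|\sigma|\le1/3$.
\end{lem}

\begin{proof}
Suppose that the assertion fails for $M=k$, for every $k$. Constant diagonal conjugation preserves solutions. So for each $k$ there are counterexamples with $t\to\infty$, $s\to s_0$ and $A$ convergent.

Along them the matrix $G$ of Section \ref{sc4} tends to the matrix with rows $(1,\dots,1)(\lim A)^j$, $0\le j<n$. This is generically invertible, by its behaviour at $\infty$. Hence the $b_j$ tend to the coefficients of the characteristic polynomial of $\lim A$, which are bounded independently of $k$.

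A diagonal choice gives one sequence of counterexamples, with $M=k$, to which Proposition \ref{model} applies. Propositions \ref{semistable} and \ref{flow} give a contradiction.
\end{proof}

We may take $M>\|B\|+1$. Along a path on which $DAD^{-1}$ is bounded, \eqref{2.1} gives
\[
d(t\mu)=l\Omega'r,\qquad dr=\Omega r+O(t^{-1}),\qquad dl=-l\Omega+O(t^{-1}),
\]
in the conjugated frame and with a suitable normalisation of $l$ and $r$. Thus $d(lr')=l\Omega'r+O(t^{-1})$. Consequently
\begin{equation}\label{8.1}
d\Sigma(A)\ll t^{-1},\qquad dI_\gamma\ll t^{-1}.
\end{equation}

Take a large integer $t_0$. Consider initial values at $(t_0,s_0)$ so close to $B$ that $\|A\|<M$, $|\Theta_\nu|<1$ and $|\Sigma(A)-\Sigma|<1/t_0$. They form a nonempty open set. For each of them we construct points $(j,s_0+\sigma_j/j)$, $j=t_0,t_0+1,\dots$, at which
\begin{equation}\label{8.2}
|\sigma_j|\le1,\qquad|A|_*<M,\qquad|\Sigma(A)-\Sigma|\ll j^{-1}\log j .
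\end{equation}
All implied constants are independent of $t_0$ and $j$.

Suppose that the $j$-th point is given. Corollary \ref{paths} yields a point $(j+1,s_0+\sigma/(j+1))$, $|\sigma|\le1/2$, at which $|A|_*$ is bounded in terms of $M$. By \eqref{8.1} its curve lies in $\mathcal U$. Lemma \ref{return} then yields the next point, with $|A|_*<M$.

Join the $j$-th point to the next by Corollary \ref{paths} (2). By \eqref{8.1}, $I_\gamma$ changes by $O(1/j)$. Initially $I_\gamma\ll1$, since $\Sigma$ satisfies \eqref{2.4}. So at the new point $I_\gamma\ll\log j$, and $\re\oint_\gamma\mu\,d\lambda\ll j^{-1}\log j$. Lemma \ref{rigid} gives \eqref{8.2} for $j+1$, which completes the induction when $t_0$ is large.

By \eqref{8.2} and Theorem \ref{thm1}, all these solutions have $\Sigma_{s_0}=\Sigma$. One of them is general. Hence $\Sigma=\Sigma_{s_0}^{\mathrm{gen}}$, and Theorem \ref{thm5} is proved. \qed

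\end{document}
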